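\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\M}{\mathfrak M}
\newcommand{\Ma}{\mathfrak M_{n,m}}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\I}{\mathcal I}
\newcommand{\Sch}{\mathcal S}
\newcommand{\W}{\mathbf W}
\newcommand{\EE}{\mathbb E}
\newcommand{\al}{\alpha}
\newcommand{\om}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\gm}{\Gamma_m}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Riesz potentials on the space of matrices]{The Hardy--Littlewood--Sobolev theorem for Riesz potentials on the space of matrices}
\author{Claude}
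\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 42B20; Secondary 44A12, 42B15}


\keywords{Riesz potentials, matrix spaces, the Radon transform, the Wallach set, the Cayley--Laplace operator, the polynomial method}

\begin{abstract}
The Riesz potential of order $\al$ on the space of real $n\times m$ matrices is the convolution with $\det(x'x)^{(\al-n)/2}$, normalized and continued analytically in $\al$. For all $n\ge m\ge2$ and every order $0<\al<n$ in the Wallach set, we prove that it maps $L^p$ to $L^q$ if and only if $1/p-1/q=\al/n$ and both $p$ and $q'$ are less than $p_0=(n+m-1)/(\al+m-1)$. Restricted weak type estimates hold at the two endpoints. The potential exists on $L^p$ exactly for $p<p_0$, which answers a question of \'Olafsson, Ournycheva, and Rubin. We deduce the Fuglede formula for the matrix Radon transform in the optimal range, and Sobolev inequalities for the Cayley--Laplace operator.
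\end{abstract}

\maketitle

\section{Introduction}

\noindent A large part of the $L^p$ theory of Radon transforms rests on fractional integration. We begin with the familiar picture in $\R^n$. The Riesz potential
\[
(I^\al f)(x)=\frac1{\gamma_n(\al)}\int_{\R^n}f(x-y)\,|y|^{\al-n}\,dy,\qquad 0<\al<n,
\]
exists for all $f\in L^p$ precisely when $p<n/\al$. By the theorem of Hardy, Littlewood, and Sobolev \cite[Chapter V]{St2}, it is bounded from $L^p$ to $L^q$ precisely when
\begin{equation}\label{classical}
\frac1p-\frac1q=\frac\al n,\qquad p<\frac n\al,\qquad q>\frac n{n-\al}.
\end{equation}
Fuglede's formula $(\hat f)^\vee=c\,I^kf$ carries this information over to the $k$-plane transform $\hat f$ and its dual.

Now replace $\R^n$ by the space $\Ma$ of real $n\times m$ matrices, $n\ge m$, and $|y|$ by $|y|_m=\det(y'y)^{1/2}$. The resulting potentials go back to Stein \cite{St1} and Gelbart \cite{Ge} for square matrices; see \cite[Chapter XVI]{FK} and \cite{Ru} for the general case. They are the negative powers of the Cayley--Laplace operator $\det(\partial'\partial)$, and they govern the Radon transform over matrix planes \cite{OR}, \cite{OOR}. After normalization, their kernels are positive measures when $\al$ lies in the Wallach set. For $\al>m-1$ the measure has the density $c\,|y|_m^{\al-n}$, and for $\al=1,\dots,m-1$ it is carried by the matrices of rank $\al$.

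For $m\ge2$ the usual proofs of \eqref{classical} break down. The kernel is singular along an unbounded curved variety. Even when it is a function, it belongs to no weak $L^r$ space, because the sets $\{|y|_m<t\}$ have infinite volume. Rubin \cite{Ru} proved that the potential of $f\in L^p$ exists if
\begin{equation}\label{old}
p<\frac n{\al+m-1}.
\end{equation}
Whether this condition is necessary is left open in \cite{Ru}, and again in the paper of \'Olafsson, Ournycheva, and Rubin \cite[Section 2.2]{OOR}, where it limits the Fuglede formula and the inversion of Riesz potentials.

The present article gives the full analog of \eqref{classical}. We show that for all $n\ge m\ge 2$ and all $\al\in(0,n)$ in the Wallach set, the potential is bounded from $L^p$ to $L^q$ if and only if
\begin{equation}\label{range}
\frac1p-\frac1q=\frac\al n,\qquad p<\frac{n+m-1}{\al+m-1},\qquad q>\frac{n+m-1}{n-\al}.
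\end{equation}
It is of restricted weak type at both ends of this segment. The second condition in \eqref{range} is also the exact condition for existence, so \eqref{old} is never sharp.

The midpoint $q=p'$ of the segment can be reached by analytic interpolation in the manner of Strichartz \cite{Str}. The problem is to leave the line of duality. The closest result known to us in this direction is that of Jeong, Kwon, and Lee \cite{JKL}, who found the optimal uniform Sobolev inequalities for non-elliptic operators of second order. For $n=m=2$ the determinant is a quadratic form, and their exponents coincide with \eqref{range} at $\al=1$.

Two different methods are needed. For $\al>(n-m+1)/2$ we combine an $L^1\to L^\infty$ bound with an $L^2$ restriction estimate. This scheme is known from Bochner--Riesz means of negative order \cite{Gut} and from \cite{JKL}. It cannot give the endpoint for smaller $\al$, where the upper bound for $p$ is at least $2$. There we use Guth's visibility theorem \cite{Gu}, \cite{CV}. The idea of applying it to Radon-like operators is due to Gressman \cite{Gr}, building on Zhang \cite{Zh}. Gressman's criterion applies when $q/p$ is the ratio of the ambient dimension to the codimension. For the variety of matrices of rank $k$, our endpoint has this property only if $k=1$. The new step is to lift the variety to the incidence manifold of the matrix Radon transform and to measure volumes there. This reduces the theorem to an inequality for determinants of quadratic forms.

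Section 2 collects the background. In Section 3 we state the main theorem and reduce it to one inequality for pairs of sets. That inequality is proved for small orders in Section 4 and for large orders in Section 5. Section 6 treats the Radon transform and the Cayley--Laplace operator.

\section{Preliminaries}

\subsection{Notation and auxiliary facts}
Throughout, $n\ge m\ge2$ and
\[
N=nm,\qquad \kappa=n+m-1,\qquad \beta=n-m+1 .
\]
Matrix spaces carry the inner product $x\cdot y=\tr(x'y)$, where $x'$ is the transpose, the corresponding norm $\|x\|$, and Lebesgue measure. For a matrix $x$ with $m$ columns we put
\[
|x|_m=\det(x'x)^{1/2},\qquad \br x=\det(I_m+x'x)^{1/2}.
\]
All sets and functions are Borel. The measure of a set $E$ is $|E|$, and its indicator is $\chi_E$. The Fourier transform is $(\F f)(y)=\int e^{ix\cdot y}f(x)\,dx$, and $p'$ is the exponent conjugate to $p$. The letters $C$ and $c$ denote positive constants depending only on dimensions, degrees, and exponents.

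The Stiefel manifold $V_{n,l}=\{\xi\in\M_{n,l}:\xi'\xi=I_l\}$ carries the invariant probability measure $d_*\xi$. For each $\xi$ we choose, in a Borel way, a frame $\eta_\xi\in V_{n,n-l}$ orthogonal to $\xi$. The integrals below do not depend on this choice. For a positive definite $n\times n$ matrix $a$ one has the Furstenberg--Tzkoni formula \cite{FT}
\begin{equation}\label{FT}
\int_{V_{n,l}}\det(\xi'a\xi)^{-n/2}\,d_*\xi=(\det a)^{-l/2}.
\end{equation}
It is obtained by evaluating $\int_{\M_{n,l}}\exp(-\tr(x'ax))\,dx$ in the polar coordinates $x=\xi r^{1/2}$.

We identify a positive definite operator $S$ on a Euclidean space with the form $S[x]=Sx\cdot x$. If the space is an orthogonal sum $H_1\oplus\dots\oplus H_j$, the successive \emph{Schur complements} of $S$ are the positive definite forms
\[
S_i[v]=\min\{S[u+v]:\ u\in H_1\oplus\dots\oplus H_{i-1}\},\qquad v\in H_i .
\]
Block elimination gives
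\begin{equation}\label{schur}
\det S=\det S_1\cdots\det S_j .
\end{equation}

\begin{lemma}\label{lvol}
Let $k\ge1$. The set $\{\om\in\M_{k,m}:\br\om\le\lam\}$ has measure at most $C\lam^{k+m-1}$ for all $\lam>0$, and at least $c\lam^{k+m-1}$ for $\lam\ge2$.
\end{lemma}

\begin{proof}
Let $\om_1,\dots,\om_k$ be the rows of $\om$. Put $r_i=I_m+\sum_{j\le i}\om_j'\om_j$ and substitute $\om_i=u_ir_{i-1}^{1/2}$ successively. Then $\det r_i=\br{u_i}^2\det r_{i-1}$, so the measure equals
\[
\int_{\br{u_1}\cdots\br{u_k}\le\lam}\ \prod_{i=1}^k\br{u_i}^{k-i}\,du_i .
\]
Integration in $u_1\in\R^m$ bounds this by
\[
C\lam^{k+m-1}\prod_{i=2}^k\int_{\R^m}\br{u_i}^{-m-i+1}du_i ,
\]
and these integrals converge. For the lower bound, restrict $u_2,\dots,u_k$ to a small ball about the origin.
\end{proof}

\subsection{Riesz potentials}
The facts in this subsection are taken from \cite[Sections 3--5]{Ru}. For $\re\al>m-1$ the function
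\[
\zeta_\al(x)=\frac{|x|_m^{\al-n}}{\gm(\al/2)},\qquad\text{where}\quad \gm(z)=\pi^{m(m-1)/4}\prod_{j=0}^{m-1}\Gamma(z-j/2),
\]
is locally integrable and tempered. It extends to an entire function of $\al$ with values in $\Sch'(\Ma)$, and
\begin{equation}\label{fe}
\F\zeta_\al=\pi^{N/2}\,2^{m\al}\,\zeta_{n-\al}.
\end{equation}
The Cayley--Laplace operator $\Delta=\det(\partial'\partial)$, $\partial=(\partial/\partial x_{i,j})$, satisfies $\Delta^j|x|_m^{\al+2j-n}=b_j(\al)|x|_m^{\al-n}$, where $b_j$ is a nonzero polynomial. By this identity and Stirling's formula, $\zeta_\al$ grows at most like $e^{C|\im\al|}$ in $\Sch'$ in each vertical strip.

For $k=1,\dots,n-1$, the distribution $\zeta_k$ is the positive measure given by
\begin{equation}\label{zk}
\int\psi\,d\zeta_k=\frac{\pi^{(n-k)m/2}}{\gm(n/2)}\int_{V_{n,n-k}}d_*\xi\int_{\M_{k,m}}\psi(\eta_\xi\om)\,d\om .
\end{equation}
For $k\ge m$ this is a formula of Blaschke--Petkantschin type \cite[Lemma 2.3]{OOR}, and it is valid for $m=1$ as well.

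Thus $\zeta_\al$ is an even positive measure for every $\al$ in
\[
\W=\{1,\dots,m-1\}\cup(m-1,n),
\]
the part of the Wallach set that lies in $(0,n)$. We write $\I^\al f=f*\zeta_\al$. The Riesz potential of \cite{Ru} and \cite{OOR} is
\[
I^\al f=2^{-m\al}\pi^{-N/2}\,\gm((n-\al)/2)\,\I^\al f,\qquad \al\ne\beta,\beta+1,\dots .
\]
We work with $\I^\al$, for which no orders have to be excluded.

\subsection{Visibility}
For a nonzero real polynomial $P$, let $Z(P)$ be its zero set, $d\sigma$ the surface measure, and $\nu$ the unit normal, which exists $\sigma$-almost everywhere. A \emph{unit cube} is an integer translate of $[0,1)^N$. The next statement is Guth's theorem \cite{Gu} in the form given in \cite[Theorem 3]{CV}, specialized to a weight that is constant on its support.

\begin{theorem}[Guth]\label{guth}
Let $F\subset\R^N$ be a finite union of unit cubes, and let $M\ge1$. There is a random nonzero polynomial $P$ of degree at most $CM|F|^{1/N}$ such that, for every unit cube $Q\subset F$, the set
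\[
\Big\{v\in\R^N:\ \|v\|\le1,\quad \EE\int_{Z(P)\cap Q}|v\cdot\nu|\,d\sigma\le1\Big\}
\]
has volume at most $CM^{-N}$. Here $C$ depends only on $N$.
\end{theorem}

The expectation $\EE$ is the average over a small ball in the unit sphere of the space of polynomials; in \cite{CV} it is called mollification.

\section{The Hardy--Littlewood--Sobolev theorem}

\subsection{Statement of the result}
For $\al\in\W$ put
\[
p_0=\frac{n+m-1}{\al+m-1},\qquad q_0=\frac{n(n+m-1)}{(m-1)(n-\al)} .
\]
Then $1/p_0-1/q_0=\al/n$ and $p_0'=\kappa/(n-\al)<q_0$.

\begin{theorem}\label{main}
Let $n\ge m\ge2$, $\al\in\W$, and $1\le p,q\le\infty$.

\noindent{\rm(i)} The integral $\I^\al f$ converges absolutely almost everywhere for every $f\in L^p(\Ma)$ if and only if $p<p_0$.

\noindent{\rm(ii)} The operator $\I^\al$ is bounded from $L^p(\Ma)$ to $L^q(\Ma)$ if and only if \eqref{range} holds.

\noindent{\rm(iii)} The operator $\I^\al$ is of restricted weak types $(p_0,q_0)$ and $(q_0',p_0')$.
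\end{theorem}

By domination, the affirmative statements extend to complex $\al$ with $m-1<\re\al<n$, with $\re\al$ in place of $\al$.

\subsection{Reduction to an inequality for sets}
For sets $E,F\subset\Ma$ of finite positive measure, let
\[
B_\al(E,F)=\int_Edx\int\chi_F(x+z)\,d\zeta_\al(z),\qquad \Lambda=\big(|E|\,|F|^{(m-1)/n}\big)^{1/\kappa}.
\]
The heart of the matter is the inequality
\begin{equation}\label{set}
B_\al(E,F)\le C\,|E|\,|F|\,\Lambda^{\al-n}=C\,|E|^{1/p_0}|F|^{1/q_0'},\qquad \al\in\W .
\end{equation}
If $E$ and $F$ are dilated by a factor $t$, then $\Lambda$ is multiplied by $t^m$, and both sides of \eqref{set} are multiplied by $t^{N+m\al}$.

Inequality \eqref{set} is proved in Theorems \ref{tint}, \ref{tlev}, and \ref{tlarge}, which together cover $\W$. Indeed, Theorem \ref{tlarge} treats $\al>\beta/2$. If $\al\le\beta/2$ is an integer, then $\al\le 2\al-1\le n-m$, and Theorem \ref{tint} applies. If $m-1<\al\le\beta/2$, then $n>3(m-1)$, and Theorem \ref{tlev} applies.

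\begin{proof}[Proof of Theorem \ref{main}, given \eqref{set}]
Since $B_\al$ is symmetric, \eqref{set} is statement (iii). The points $(1/p_0,1/q_0)$ and $(1/q_0',1/p_0')$ are the ends of the segment \eqref{range}, on which $p<q$. The Marcinkiewicz theorem \cite[Chapter V, Theorem 3.15]{SW} and monotone convergence therefore give the sufficiency in (ii).

Next, the $\zeta_\al$-measure of a unit ball is bounded independently of its center. For integer $\al$ this is clear from \eqref{zk}. For $\al>m-1$, write $|y|_m$ as the product of the distances from each column of $y$ to the span of the preceding ones, and integrate over the columns in reverse order. Each span has codimension at least $\beta>n-\al$, so each integral is bounded. Hence $\I^\al|f|$ is locally integrable for $f\in L^1$. If $p<p_0$, then $L^p\subset L^1+L^{p_1}$ with $\max(p,q_0')<p_1<p_0$, and the sufficiency in (i) follows.

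For the converse, we note that
\begin{equation}\label{low}
\zeta_\al\{y:\br y\le\lam\}\ge c\,\lam^{\al+m-1},\qquad\lam\ge2 .
\end{equation}
For $\al=k$ this follows from \eqref{zk} and Lemma \ref{lvol}, because $\br{\eta_\xi\om}=\br\om$. For $\al>m-1$, use $|y|_m\le\br y$ and the same lemma with $k=n$. Now let
\[
f=\sum_{j\ge1}j^{-1}\,2^{-j(\al+m-1)}\chi_{\{\br x\le2^j\}} .
\]
The shell $2^{j-1}<\br x\le2^j$ has measure at most $C2^{j\kappa}$, and $f\le Cj^{-1}2^{-j\kappa/p_0}$ on it. Since $p_0>1$, we get $f\in L^p$ for all $p\ge p_0$. On the other hand,
\[
I_m+(x-y)'(x-y)\le2(1+\|x\|^2)(I_m+y'y),
\]
so $\br{x-y}\le A\br y$ with $A=A(x)$. By \eqref{low}, the $j$th term of $f$ contributes at least $cA^{-(\al+m-1)}/j$ to $(\I^\al f)(x)$ for large $j$. Thus $\I^\al f\equiv\infty$, and (i) is proved.

Finally, suppose that $\I^\al$ maps $L^p$ boundedly to $L^q$. Dilations give $1/p-1/q=\al/n$, and (i) gives $p<p_0$. As the kernel is even and positive, $\I^\al$ also maps $L^{q'}$ to $L^{p'}$, whence $q'<p_0$.
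\end{proof}

\section{Potentials of small order}

\subsection{Some heuristics}
This subsection is motivation only. Guth's theorem attaches to each point of a set $F$ an ellipsoid of volume comparable to $|F|$. A variety of bounded degree meets $F$, on average, no more than its tangent planes meet these ellipsoids. Take the ellipsoid to be the unit ball, and let $z$ be a matrix of rank $k$ with nonzero singular values $s_1,\dots,s_k$. The tangent plane predicts the value $\prod s_i^{k-n}$ for the $\zeta_k$-measure of the unit ball about $z$. This is much too large when some $s_i$ are small, since the variety is strongly curved there.

We shall therefore work with pairs $(z,\xi)$ such that $\xi'z=0$. The motion of $\xi$ records the curvature, and the prediction becomes $\prod(1+s_i^2)^{(k-n)/2}=\br z^{k-n}$. By Lemma \ref{lvol}, this is the quantity that produces $p_0$. We first justify the lifting, and then show that other ellipsoids behave no worse than the ball.

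\subsection{A metric adapted to a set}
For $L=0$ the following lemma is essentially \cite[Lemma 1]{Gr}. Its proof uses the translation argument of \cite{Zh}. We need it with additional variables, in which the metric stays Euclidean.

\begin{lemma}\label{lmetric}
Let $F\subset\R^N$ be a finite union of unit cubes. There are positive definite operators $\Sigma_y$ on $\R^N$, $y\in F$, constant on each cube and with $\det\Sigma_y=|F|^2$, which have the following property. Let $W\subset F\times[-1,1]^L$ be a set on which $b<N+L$ polynomials of degree at most $d$ vanish and have linearly independent differentials. Then the $(N+L-b)$-dimensional volume of $W$ in the metric $\Sigma_y^{-1}\oplus I_L$ is at most $C(N,L,d)$.
\end{lemma}

\begin{proof}
Apply Theorem \ref{guth} with $M=N|F|$. Multiply $P$ by the linear functions defining the $N$ coordinate hyperplanes through the center of each cube of $F$. The new polynomial, still called $P$, has degree at most an integer $D\le CM|F|^{1/N}$. For each cube $Q\subset F$,
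\[
s_Q(v)=\EE\int_{Z(P)\cap Q}|v\cdot\nu|\,d\sigma
\]
is a norm with $s_Q(v)\ge\|v\|$. Consequently,
\[
|\{s_Q\le D\}|\le CD^NM^{-N}\le C|F| .
\]
By John's theorem, this convex body lies in a centered ellipsoid of comparable volume. Thus there is $\Sigma_Q$ with
\[
\Sigma_Q^{-1}[v]^{1/2}\le s_Q(v)/D,\qquad \det\Sigma_Q\le C|F|^2 .
\]
Put $\Sigma_y=\Sigma_Q$ for $y\in Q$. It suffices to prove the volume bound for these operators: multiplying each by a scalar to make its determinant $|F|^2$ increases lengths by at most a constant factor.

Let $(y,\theta)$ be the coordinates in $\R^N\times\R^L$, and set
\[
\tilde P(y,\theta)=P(y)\prod_{i=1}^L\prod_{s=0}^{D-1}(\theta_i-s/D),\qquad \tilde Q=Q\times[0,1)^L .
\]
Then $\deg\tilde P\le(L+1)D$. For $u=(v,\theta)$ we have
\begin{equation}\label{dir}
\EE\int_{Z(\tilde P)\cap\tilde Q}|u\cdot\nu|\,d\sigma=s_Q(v)+D\sum_i|\theta_i|\ge D\,\|u\|_Q ,
\end{equation}
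where $\|u\|_Q^2=\Sigma_Q^{-1}[v]+\|\theta\|^2$. Replace $\tilde P$ by its square-free part, and let $Z$ be the set of its zeros with nonzero gradient. This discards only a $\sigma$-null set.

Put $j=N+L-b$ and take independent copies $Z_1,\dots,Z_j$ of $Z$. Let $X$ be the set of all $(w,z_1,\dots,z_j)$ with $w\in W$ and $z_i\in Z_i\cap\tilde Q$, where $Q$ is the cube over which $w$ lies. Consider the equidimensional map
\[
\Psi:X\to[-2,2]^{(N+L)j},\qquad \Psi(w,z_1,\dots,z_j)=(z_1-w,\dots,z_j-w).
\]
Its Euclidean Jacobian is $J\Psi=|\det(e_s\cdot\nu(z_i))|$, where $e_1,\dots,e_j$ is an orthonormal basis of the tangent space $T_wW$. A preimage of $(a_1,\dots,a_j)$ at which $J\Psi\ne0$ is determined by a nondegenerate solution $w$ of $N+L$ polynomial equations: the $b$ equations of $W$ and the $j$ equations $w+a_i\in Z_i$. By B\'ezout's theorem there are at most $CD^j$ such solutions. The area formula gives
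\begin{equation}\label{up}
\int_XJ\Psi\le CD^j .
\end{equation}

Now fix $w$, and let $u_1,\dots,u_j$ be a basis of $T_wW$ that is orthonormal for $\|\cdot\|_Q$. Put $U(z)=(u_s\cdot\nu(z))_{s=1}^j\in\R^j$. By \eqref{dir}, $\EE\int_{Z\cap\tilde Q}|a\cdot U|\,d\sigma\ge D$ for every unit vector $a\in\R^j$. The same bound therefore holds with $|a\cdot U|$ replaced by the distance from $U$ to any fixed proper subspace. The absolute value of a determinant is the product of the distances from each column to the span of the preceding ones. Integrating in $z_j,\dots,z_1$ successively, we obtain
\[
\EE\int|\det(U(z_1),\dots,U(z_j))|\,d\sigma(z_1)\cdots d\sigma(z_j)\ge D^j .
\]
The Jacobian $J\Psi$ is this determinant times the density, at $w$, of the new volume of $W$ relative to the Euclidean one. Hence $\EE\int_XJ\Psi\ge D^j\vol(W)$, and \eqref{up} completes the proof.
\end{proof}

\subsection{Incidence manifolds}
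Fix $1\le k\le n-m$, and put
\[
l=n-k,\qquad \Omega=V_{n,l}\times\M_{k,m},\qquad d\mu=d_*\xi\,d\om .
\]
We shall treat the measure $\zeta_k$ and the level sets of $|z|_m$ together, using a real parameter $r$. \emph{The values $r\ne0$ are allowed only when $k=m-1$.} For $r=0$, all terms containing $r$ are to be omitted.

Let $z^\circ$ denote the matrix $z$ without its last column. Put $h(z)=1/|z^\circ|_{m-1}$ wherever $z^\circ$ has full rank, and let $e\in\M_{l,m}$ have $1$ in position $(1,m)$ and zeros elsewhere. Define
\[
\Phi_r(z,\xi)=\xi'z-r\,h(z)\,e,\qquad z_r(\xi,\om)=\eta_\xi\om+r\,h(\eta_\xi\om)\,\xi e .
\]
Since $h$ does not depend on the last column, the solutions of $\Phi_r(z,\xi)=0$ are exactly the matrices $z=z_r(\xi,\om)$.

By \eqref{zk}, the image of $\mu$ under $z_0$ is a multiple of $\zeta_k$. If $k=m-1$, then $|z_r|_m=|r|$, and
\begin{equation}\label{levels}
\int_{\Ma}\psi(z)\,dz=c\int_\R|r|^{n-m}\,dr\int_\Omega\psi(z_r)\,d\mu .
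\end{equation}
To check this, write $z^\circ=\eta_\xi\om^\circ$. Formula \eqref{zk} for $\M_{n,m-1}$ gives $dz^\circ=c\,|\det\om^\circ|^l\,d\om^\circ d_*\xi$. The last column of $z$ is $\eta_\xi v+\xi u$, where $v$ is the last column of $\om$ and $u\in\R^l$. Polar coordinates in $u$ and the right $O(l)$-invariance of $d_*\xi$ allow us to replace $\xi u$ by $s$ times the first column of $\xi$, and $du$ by $c|s|^{l-1}ds$. The substitution $s=r/|\det\om^\circ|$ yields \eqref{levels}, since $l-1=n-m$.

For $(\xi,\om)\in\Omega$, define a linear map $A_r:\Ma\times\M_{k,l}\to\M_{l,m}$ by
\[
A_r(v,\Theta)=\xi'v+\Theta'\om-r\,dh(v)\,e .
\]
Here $dh$ is the differential of $h$ at $\eta_\xi\om$, which is also its differential at $z_r$. For a positive definite operator $\Sigma$ on $\Ma$, put
\[
J_r=J_r(\Sigma;\xi,\om)=\det\big(A_r(\Sigma\oplus I)A_r^*\big)^{1/2}.
\]

\begin{lemma}\label{linc}
Let $F\subset\Ma$ be a finite union of unit cubes, and let $\Sigma_y$ be as in Lemma \ref{lmetric}. For every $x\in\Ma$ and every admissible $r$,
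\[
\int_\Omega\chi_F(y)\,J_r(\Sigma_y;\xi,\om)\,d\mu\le C|F|,\qquad y=x+z_r(\xi,\om).
\]
\end{lemma}

\begin{proof}
Write $z=y-x$, and let
\[
W=\{(y,\xi)\in F\times V_{n,l}:\ \Phi_r(z,\xi)=0\}\subset F\times[-1,1]^{nl}.
\]
For fixed $\xi$, use the orthogonal coordinates $z=\eta_\xi\om+\xi t$, $t\in\M_{l,m}$. Since $h$ does not involve the last column of $t$, we have $\det(\partial\Phi_r/\partial t)=1$. Hence the equations $\Phi_r=0$ and the $l(l+1)/2$ equations $\xi'\xi=I_l$ have independent differentials on $W$. They are polynomial, except for the $(1,m)$ entry of $\Phi_r$ when $r\ne0$. We replace that entry by
\[
(\xi'z)_{1,m}^2\,|z^\circ|_{m-1}^2-r^2 ,
\]
which differs from it by a smooth factor that does not vanish on $W$. All degrees are at most $2m+2$. Lemma \ref{lmetric} gives $\vol(W)\le C$, uniformly in $x$ and $r$.

On the other hand, in the metric of that lemma the manifold $F\times V_{n,l}$ has the volume element
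\[
c\,(\det\Sigma_y)^{-1/2}\,dy\,d_*\xi=c\,|F|^{-1}\,dt\,d\mu .
\]
As $\det(\partial\Phi_r/\partial t)=1$, the volume element of the level set $W$ is
\[
c\,|F|^{-1}\det(d\Phi_r\,d\Phi_r^{*})^{1/2}\,d\mu,
\]
where the adjoint is taken in the same metric. The vectors $(v,\eta_\xi\Theta)$ form a subspace of the tangent space of $F\times V_{n,l}$. On this subspace the metric is $\Sigma_y^{-1}[v]+\|\Theta\|^2$, and $d\Phi_r$ equals $A_r$. Restriction to a subspace can only decrease the form $d\Phi_r\,d\Phi_r^*$. So the last volume element is at least $c\,|F|^{-1}J_r\,d\mu$, and the lemma follows.
\end{proof}

\subsection{An inequality for determinants}
The next lemma shows that $J_0$ is seldom small, whatever the shape of the ellipsoid.

\begin{lemma}\label{ldet}
Let $\tau=(k+m-1)/l$ and $\tau<s\le n/m$. For every positive definite $\Sigma$ on $\Ma$ and every $\lam>0$,
\[
\int_\Omega\min\big(1,(\lam/J_0)^s\big)\,d\mu\le C\,\lam^\tau\,(\det\Sigma)^{-(m-1)/(2n)} .
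\]
\end{lemma}

\begin{proof}
For $\om\in\M_{k,m}$, define a form $S$ on $\Ma$ and a number $G(\om)$ by
\[
S[x]=\Sigma[x]+\|x\om'\|^2,\qquad G(\om)=(\det S)^{1/(2n)} .
\]
Since $A_0^*t=(\xi t,\om t')$, the quantity $J_0^2$ is the determinant of the form $t\mapsto S[\xi t]$ on $\M_{l,m}$.

We first decompose by columns. Let $S_1,\dots,S_m$ be the Schur complements of $S$; they are forms on $\R^n$. The $j$th Schur complement of $t\mapsto S[\xi t]$ is at least $\xi'S_j\xi$, because its minimum is taken over a smaller set. By \eqref{schur}, $J_0^2\ge\prod_j\det(\xi'S_j\xi)$. H\"older's inequality and \eqref{FT} give
\[
\int_{V_{n,l}}J_0^{-n/m}\,d_*\xi\le\prod_{j=1}^m(\det S_j)^{-l/(2m)}=G(\om)^{-ln/m}.
\]
As $s\le n/m$, Jensen's inequality yields
\begin{equation}\label{step1}
\int_{V_{n,l}}\min\big(1,(\lam/J_0)^s\big)\,d_*\xi\le\min\big(1,(\lam\,G(\om)^{-l})^s\big).
\end{equation}

We now decompose by rows. Let $R_1,\dots,R_n$ be the Schur complements of $\Sigma$; they are forms on $\R^m$. Put
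\[
\delta_i=(\det R_i)^{1/2},\qquad \delta=(\delta_1\cdots\delta_n)^{1/n}=(\det\Sigma)^{1/(2n)} .
\]
The form $\|x\om'\|^2$ is the sum of the values of $\om'\om$ on the rows of $x$. Hence the $i$th Schur complement of $S$ is at least $R_i+\om'\om$, and
\[
G(\om)^n\ge\prod_{i=1}^n\det(R_i+\om'\om)^{1/2}=\delta^n\prod_{i=1}^n\br{\om R_i^{-1/2}} .
\]
Given $T>0$, the numbers $T_i=(T/\delta)(\delta/\delta_i)^{k/(k+m-1)}$ have product $(T/\delta)^n$. So $G(\om)\le T$ implies $\br{\om R_i^{-1/2}}\le T_i$ for at least one $i$. By Lemma \ref{lvol},
\begin{equation}\label{step2}
|\{\om:G(\om)\le T\}|\le C\sum_{i=1}^n\delta_i^k\,T_i^{k+m-1}=Cn\,T^{k+m-1}\delta^{1-m}.
\end{equation}
By \eqref{step1} and \eqref{step2}, the integral in the lemma is at most
\[
\sum_{j\ge0}2^{-(j-1)s}\,|\{G^l\le2^j\lam\}|\le C\lam^\tau\delta^{1-m}\sum_{j\ge0}2^{j(\tau-s)},
\]
and the last series converges.
\end{proof}

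\subsection{Proof of the inequality for sets}

\begin{theorem}\label{tint}
Inequality \eqref{set} holds for $\al=k=1,\dots,n-m$.
\end{theorem}

\begin{proof}
The set $F$ lies in an open set of measure at most $2|F|$. That open set is an increasing union of sets, each consisting of finitely many dyadic cubes of equal size. By monotone convergence and dilation, we may assume that $F$ is a finite union of unit cubes. Let $\Sigma_y$ be as in Lemma \ref{lmetric}.

Up to a constant factor, $B_k(E,F)$ is the $dx\,d\mu$-measure of the set of all $(x,\xi,\om)$ with $x\in E$ and $y=x+z_0(\xi,\om)\in F$. Split this set according to the size of $J_0(\Sigma_y;\xi,\om)$. By Lemma \ref{linc}, applied for each $x$, the part where $J_0>\lam$ has measure at most $C|E||F|/\lam$. In the other part, take $y$ as the variable instead of $x$. Since $\tau\le(n-1)/m$, Lemma \ref{ldet} applies for each $y$ with $s=n/m$. We obtain
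\begin{equation}\label{split}
B_k(E,F)\le C\big(\lam^{-1}|E||F|+\lam^\tau|F|^{1-(m-1)/n}\big).
\end{equation}
Take $\lam=\Lambda^l$. Then $\lam^{1+\tau}=\Lambda^\kappa=|E||F|^{(m-1)/n}$, and both terms equal $|E||F|\Lambda^{k-n}$.
\end{proof}

\begin{theorem}\label{tlev}
Let $n>3(m-1)$. For all $\e>0$,
\begin{equation}\label{small}
\big|\{(x,y)\in E\times F:\ |x-y|_m<\e\}\big|\le C\,(\e/\Lambda)^{n-m+1}\,|E|\,|F| .
\end{equation}
Consequently, \eqref{set} holds for $m-1<\al<n$.
\end{theorem}

\begin{proof}
Take $k=m-1$. Then $l=\beta$, and the hypothesis means that $\tau=2(m-1)/\beta<1$. As before, we may assume that $F$ is a finite union of unit cubes; a dilation by $t$ replaces $\e$ by $t^m\e$.

The number $J_r$ is the norm of the exterior product of the rows of $A_r(\Sigma\oplus I)^{1/2}$. Only the row with index $(1,m)$ depends on $r$, and it does so affinely. Thus $J_r=\|w_0+rw_1\|$ with $\|w_0\|=J_0>0$. Projecting onto $w_0$, we get $J_r\ge J_0|1+ar|$, where $a$ is real and independent of $r$.

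For $\delta>0$, the set $\{|r|<\e:|1+ar|\le\delta\}$ has length at most $4\e\min(1,\delta)$. This is trivial for $\delta\ge1/2$. For $\delta<1/2$ the set is empty unless $|a|\e>1/2$, and then its length is at most $2\delta/|a|$. Taking $\delta=\lam/J_0$ and using Lemma \ref{ldet} with $s=1$, we find
\begin{equation}\label{avr}
\int_{-\e}^\e\mu\{J_r(\Sigma_y;\cdot)\le\lam\}\,dr\le C\e\,\lam^\tau|F|^{-(m-1)/n},\qquad y\in F .
\end{equation}

By \eqref{levels}, the left side of \eqref{small} is at most
\[
C\e^{n-m}\int_{-\e}^\e dr\int_Edx\int_\Omega\chi_F(x+z_r)\,d\mu .
\]
Split the triple integral as in the previous proof, using Lemma \ref{linc} where $J_r>\lam$ and \eqref{avr} where $J_r\le\lam$. It is bounded by $C\e$ times the right side of \eqref{split}. The choice $\lam=\Lambda^l$ gives \eqref{small}.

Now let $m-1<\al<n$, so that $0<n-\al<\beta$. Dividing $E\times F$ according to the dyadic size of $|x-y|_m/\Lambda$, we get
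\[
\int_E\int_F|x-y|_m^{\al-n}\,dy\,dx\le C|E||F|\Lambda^{\al-n}\Big(1+\sum_{j\ge0}2^{j(n-\al-\beta)}\Big).
\]
The series converges, and \eqref{set} follows.
\end{proof}

\section{Potentials of large order}

\subsection{A restriction estimate}
Define $\rho\in(1,2)$ by $1/\rho'=(m-1)/(2n)$. We need a uniform estimate of Stein--Tomas type for the level sets of $|y|_m$.

\begin{lemma}\label{lres}
For all $g\in\Sch(\Ma)$ and $T>0$,
\[
\int_{T\le|y|_m\le2T}|(\F g)(y)|^2\,dy\le C\,T^\beta\,\|g\|_\rho^2 .
\]
\end{lemma}

\begin{proof}
The function $a(w)=e^{w^2}\gm((m-1-w)/2)$ is holomorphic for $\re w<1$, apart from a simple pole at $w=0$. Consider the entire family of tempered distributions
\[
K_z=\frac1{2\pi i}\int_{\re w=-1/2}a(w)\,\zeta_{z+w}\,dw .
\]
It grows at most exponentially in vertical strips.

If $\re z=n$, then $\re(z+w)>m-1$, and $K_z$ is the function
\[
K_z(x)=\frac1{2\pi i}\int_{\re w=-1/2}\frac{a(w)\,|x|_m^{z+w-n}}{\gm((z+w)/2)}\,dw .
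\]
For $|x|_m\ge1$ it is bounded by $Ce^{C|\im z|}$. For $0<|x|_m<1$, move the contour to $\re w=1/2$. The new integral and the residue at $w=0$ obey the same bound. So convolution with $K_z$ maps $L^1$ to $L^\infty$ with norm at most $Ce^{C|\im z|}$.

If $\re z\le\beta$, then $\re(n-z-w)>m-1$. By \eqref{fe}, $\F K_z$ is the function
\begin{equation}\label{FK}
(\F K_z)(y)=\frac{\pi^{N/2}}{2\pi i}\int_{\re w=-1/2}\frac{a(w)\,u^{-z-w}}{\gm((n-z-w)/2)}\,dw,\qquad u=\frac{|y|_m}{2^m}.
\end{equation}
For $\re z=0$ it is bounded by $Ce^{C|\im z|}$: directly if $u\le1$, and after the same shift of contour if $u>1$. This gives a bound from $L^2$ to $L^2$.

We apply Stein's interpolation theorem \cite[Chapter V, Theorem 4.1]{SW} in the strip $0\le\re z\le n$. To meet its hypotheses, one may convolve $K_z$ with a smooth approximate identity, which preserves both bounds, and then pass to the limit. Since $1/\rho=1/2+\beta/(2n)$, the result is
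\[
\|K_\beta*g\|_{\rho'}\le C\|g\|_\rho .
\]
At $z=\beta$ the gamma functions in \eqref{FK} cancel, and
\[
(\F K_\beta)(y)=c\,u^{-\beta}\exp\big(-(\log u)^2/4\big)>0 .
\]
By Parseval's formula, $\int\F K_\beta\,|\F g|^2\le C\|g\|_\rho^2$. This proves the lemma for $T=1$. The general case follows by dilation, because $m\beta+2N/\rho'=N$.
\end{proof}

\subsection{Proof of the inequality for sets}

\begin{theorem}\label{tlarge}
Inequality \eqref{set} holds for all $\al\in\W$ with $\al>(n-m+1)/2$.
\end{theorem}

\begin{proof}
For real $s\ne\al$, put
\[
H_s=\frac1{2\pi i}\int_{\re z=s}\frac{e^{(z-\al)^2}}{z-\al}\,\zeta_z\,dz .
\]
By Cauchy's theorem, $\zeta_\al=H_n-H_{\beta/2}$, and $H_{\beta/2}=H_{\beta/2\pm\e}$ for a small fixed $\e>0$. The distribution $H_n$ is a bounded function. If $s<\beta$, then by \eqref{fe}, $\F H_s$ is a function bounded by $C_s|y|_m^{-s}$. Therefore
\[
|(\F H_{\beta/2})(y)|^2\le C\,|y|_m^{-\beta}\min\big(|y|_m^{2\e},|y|_m^{-2\e}\big).
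\]
Summing the estimates of Lemma \ref{lres} over $T=2^j$, $j\in\mathbb Z$, we get $\|H_{\beta/2}*g\|_2\le C\|g\|_\rho$. Thus, for Schwartz functions $f$ and $g$,
\[
\Big|\int f\,\I^\al g\,dx\Big|\le C\big(\|f\|_1\|g\|_1+\|f\|_2\|g\|_\rho\big).
\]
Approximate $\chi_E$ and $\chi_F$ by nonnegative Schwartz functions, almost everywhere and in $L^1\cap L^2$. Since $\zeta_\al$ is a positive measure, Fatou's lemma gives
\[
B_\al(E,F)\le C\big(|E||F|+|E|^{1/2}|F|^{1/\rho}\big)=C|E||F|\big(1+\Lambda^{-\kappa/2}\big).
\]
This is \eqref{set} when $\Lambda=1$, and a dilation reduces the general case to this one.
\end{proof}

The proof of Theorem \ref{main} is now complete.

\section{The Radon transform and the Cayley--Laplace operator}

\subsection{The Fuglede formula}
Let $1\le k\le n-1$. The Radon transform over the matrix planes $\{x:\xi'x=t\}$, where $\xi\in V_{n,n-k}$ and $t\in\M_{n-k,m}$, and its dual are
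\[
\hat f(\xi,t)=\int_{\M_{k,m}}f(\eta_\xi\om+\xi t)\,d\om,\qquad \check\varphi(x)=\int_{V_{n,n-k}}\varphi(\xi,\xi'x)\,d_*\xi .
\]
Ournycheva and Rubin \cite{OR} showed that $\hat f$ exists almost everywhere for all $f\in L^p$ exactly when $p<(n+m-1)/(k+m-1)$. The Fuglede formula was justified in the smaller range \eqref{old}; see \cite{Ru}, \cite{OOR}. The gap can now be closed.

\begin{corollary}
If $f\in L^p(\Ma)$ and $1\le p<(n+m-1)/(k+m-1)$, then $(\hat f)^\vee$ converges absolutely almost everywhere, and
\[
(\hat f)^\vee=\pi^{(k-n)m/2}\,\gm(n/2)\,\I^kf .
\]
The estimate $\|(\hat f)^\vee\|_q\le C\|f\|_p$ holds if and only if $p$ and $q$ satisfy \eqref{range} with $\al=k$.
\end{corollary}

\begin{proof}
We have $\hat f(\xi,\xi'x)=\int f(x+\eta_\xi\om)\,d\om$. For $f\ge0$, the formula therefore follows from \eqref{zk}, with both sides possibly infinite. It remains to apply Theorem \ref{main}.
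\end{proof}

\subsection{Sobolev inequalities}
The operator $\Delta=\det(\partial'\partial)$ has order $2m$. It is not elliptic, since its symbol $(-1)^m|y|_m^2$ vanishes on all matrices of rank less than $m$. Nevertheless, its powers gain as much integrability as homogeneity permits.

\begin{corollary}
Let $j$ be a positive integer with $2j\le n-m$, and let $p$ and $q$ satisfy \eqref{range} with $\al=2j$. Then
\[
\|u\|_q\le C\,\|\Delta^ju\|_p,\qquad u\in\Sch(\Ma).
\]
\end{corollary}

\begin{proof}
Since $n-2j>m-1$, formula \eqref{fe} shows that $\F\zeta_{2j}$ is a positive multiple of the locally integrable function $|y|_m^{-2j}$. Hence $u$ is a constant multiple of $\I^{2j}\Delta^ju$, and Theorem \ref{main}(ii) applies.
\end{proof}

\end{document}
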